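\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill\rule{2.1mm}{2.1mm}\medskip}

\begin{document}
\title{{\bf Weil-Petersson Volumes of Moduli of Hypersurfaces:}\\
{\Large\bf The Large Degree Limit}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the order of growth of the Weil-Petersson volume of the moduli space of smooth hypersurfaces of degree $d$ in $\PP^{n+1}$. For every $n\geq1$, the $N$-th root of this volume, where $N$ is the dimension of the moduli space, tends to a positive finite constant as $d\to\infty$. The same limit occurs for hypersurfaces in any toric Fano manifold with a polarization proportional to $-K$. It is a lower bound for every ambient manifold whose canonical class is proportional to the polarization.
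\end{abstract}

\section{Introduction}
A projective manifold $X$ with ample canonical bundle carries a unique K\"ahler-Einstein metric with ${\rm Ric}(g)=-g$ (\cite{A,Y}). The $L^2$ norm of harmonic Kodaira-Spencer forms then defines the Weil-Petersson metric on the moduli space of $X$. A basic problem is to find how the volume of this metric grows with the complexity of $X$.

For curves the problem has a long history. Penner, Grushevsky and Schumacher-Trapani (\cite{Pe,Gr,ST}) showed that the volume of $\cM_g$ is $(2g)!$ up to a factor exponential in $g$. Mirzakhani and Zograf (\cite{Mi,MiZ}) obtained much finer asymptotics. Manin and Zograf (\cite{MZ}) treated fixed genus and many marked points.

Much less is known in higher dimension. By Fujiki-Schumacher, Schumacher and Song-Sturm-Wang (\cite{FS,Sc,SSW}), the volume is a self-intersection number of the CM line bundle on the compactification by stable varieties. In particular it is finite. The CM bundle is ample (\cite{PX}), effective forms of its positivity are studied in \cite{CPT}, and Alexeev (\cite{Al}) has computed the relevant classes on some special moduli spaces. To our knowledge the order of growth has not been found even for the most classical sequence, the hypersurfaces of degree $d$, and not even for plane curves. The difficulty is that the stable limits of hypersurfaces of large degree are not classified, so the intersection number cannot be evaluated on an explicit space. In this paper we solve the problem for hypersurfaces of every dimension.

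Fix $n\geq1$. Throughout, $Y$ is a projective manifold of dimension $n+1$ and $L$ is a very ample line bundle with
\begin{equation}\label{prop}
K_Y\sim_\QQ cL\quad\text{for some }c\in\QQ .
\end{equation}
Let $G$ be the group of projective transformations that preserve the image of $Y$ under $|L|$. For large $d$, let $\cM_d(Y)$ be the space of smooth members of $|dL|$ modulo $G$, and let $N_d$ be its dimension. We write $\cM_d$ when $(Y,L)=(\PP^{n+1},\cO(1))$. The form $\omega_{WP}$ is normalized as in 2.1, so that its class is $\kappa_1$ when $n=1$, and $\Vol$ is the integral of $\omega_{WP}^{N_d}/N_d!$. The first result is proved in 5.1.

\begin{theorem}\label{main}
For every $n\geq1$ there is a constant $v_n$, with $0<v_n\leq e\,(n+2)!$, such that
\[
\lim_{d\to\infty}\Vol(\cM_d)^{1/N_d}=v_n .
\]
Moreover $\Vol(\cM_d)\leq v_n^{N_d}\,d^{\,Cd^n}$ for large $d$, where $C$ depends only on $n$.
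\end{theorem}

Thus the locus of plane curves of genus $g$ has volume $v_1^{\,g+o(g)}$. By comparison, the corresponding root of the volume of all of $\cM_g$ grows like $g^{2/3}$.

The upper bound on $v_n$ is elementary. Positivity and the existence of the limit come from an approximate supermultiplicativity of the volume, which we prove in three steps. In section 3 we bound the height of a hypersurface over a function field, in suitable coordinates, by $d^C$ times its CM degree. It follows that passing to codimension $i$ in moduli costs at most a factor $d^{\,Ci}$. In 4.1 we construct a degeneration whose stable limit has, up to birational equivalence, many hypersurfaces of smaller degree among its components. We never need to identify the rest of that limit. In 4.2 we show that these components vary independently in sufficiently many directions.

The degeneration is Viro's patchworking (\cite{V}), which has been used to compare large and small degrees in the topology of real hypersurfaces (see \cite{Bi}). We carry it out on $Y$ by means of leading monomials, as in \cite{An,AKL}. The use of nef direct images and multiplication maps in section 3 is modeled on Koll\'ar's ampleness lemma (\cite{K90}).

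The same three steps give the following result, proved in 5.2.

\begin{theorem}\label{gen}
For every $(Y,L)$ satisfying \eqref{prop},
\[
v_n\leq\liminf_{d\to\infty}\Vol(\cM_d(Y))^{1/N_d}\leq\limsup_{d\to\infty}\Vol(\cM_d(Y))^{1/N_d}\leq e\,(n+2)! .
\]
If $Y$ is toric, the limit exists and equals $v_n$.
\end{theorem}

This applies to every polarized K3 surface, abelian variety or Calabi-Yau manifold, and to Fano and canonically polarized manifolds with their natural polarizations. We do not compute $v_n$, and we do not know whether the limit exists and equals $v_n$ for non-toric $Y$.

\medskip\noindent{\bf Note on notation:} The degree $d$ is always large. The letter $C$ denotes constants that depend only on the polarized manifolds under discussion, never on degrees. The number $e$ is the base of the natural logarithm.

\section{Volumes as intersection numbers}
This section collects the results that we quote and expresses the volume in terms of two nef classes on a linear system.

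\subsection{Stable families}
Let $\overline{\mathfrak M}$ be the coarse moduli space of stable varieties, in the sense of Koll\'ar and Shepherd-Barron, of dimension $n$ and given canonical volume. We use three facts.
\begin{itemize}
\item[(S1)] The space $\overline{\mathfrak M}$ is projective. A morphism from a projective variety to $\overline{\mathfrak M}$ is induced by a stable family on a smooth generically finite cover. A stable family over a smooth curve with smooth general fibre has a total space with canonical singularities (\cite{K23,Fn}).
\item[(S2)] For a stable family $\cX\to B$ over a smooth projective curve, $K_{\cX/B}$ is nef. There is an ample $\QQ$-line bundle $\lambda$ on $\overline{\mathfrak M}$, the {\bf CM bundle}, whose degree on $B$ is $K_{\cX/B}^{n+1}$ (\cite{Fn,PX}).
\item[(S3)] For a smooth family, let $\omega_{WP}$ be the fibre integral of the $(n+1)$-st power of the Chern form of the K\"ahler-Einstein metric on the relative canonical bundle. This is the $L^2$ Weil-Petersson form times a constant depending only on $n$ (\cite{FS,Sc}). For a stable family with smooth general fibre, it extends to a closed positive current in $c_1(\lambda)$ with bounded local potentials (\cite{SSW}). Hence, over a smooth projective base of dimension $N$, the integral of $\omega_{WP}^N$ over the locus of smooth fibres is $\lambda^N$.
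\end{itemize}

Let $Z$ be a smooth canonically polarized variety over the algebraic closure of $\CC(B)$. Choose a finite cover $B'\to B$ over which $Z$ has a stable model $\mathcal Z$, and put $\kappa(Z)=K_{\mathcal Z/B'}^{n+1}/\deg(B'/B)$.

\begin{lm}\label{comp}
Let $\cX\to B$ be a stable family over a smooth projective curve. Suppose that its geometric generic fibre has distinct irreducible components birational to smooth canonically polarized varieties $Z_1,\dots,Z_k$. Then $K_{\cX/B}^{n+1}\geq\sum_i\kappa(Z_i)$.
\end{lm}
\pf After a base change, all components and birational maps are defined over $\CC(B)$, and each $Z_i$ has a stable model $\mathcal Z_i$ over $B$. On a component $\cX_i$ of the normalization of $\cX$, the pullback of $K_{\cX/B}$ is a nef divisor $K_{\cX_i/B}+\Delta_i$ with $\Delta_i\geq0$. Its top self-intersection is its volume, and $K_{\cX/B}^{n+1}$ is the sum of these volumes.

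Suppose $\cX_i$ is birational to $\mathcal Z_i$. Since $\mathcal Z_i$ has canonical singularities, its relative pluricanonical forms are regular on $\cX_i$. So the volume in question is at least $\kappa(Z_i)$. \eop

\begin{lm}\label{surv}
Let $\cX$ be a stable family with smooth general fibre over a smooth curve, over an algebraically closed field of characteristic zero. A prime divisor of general type on a birational model of $\cX$ is not exceptional over $\cX$.
\end{lm}
\pf By (S1), $\cX$ is klt. Given an exceptional divisor, take a log resolution on which it appears, and give all exceptional divisors the coefficient $1-\epsilon$. The minimal model program over $\cX$ contracts all of them (\cite{BCHM}). They are therefore uniruled (\cite{Ka}), and so not of general type. \eop

\subsection{Nef classes}
A {\bf nef class over} a projective variety $T$ is a nef $\QQ$-divisor class on some projective birational model of $T$. Intersection numbers are computed on a common model. We write $\alpha\leq\beta$ if $\beta-\alpha$ has nonnegative degree on all curves that meet some nonempty Zariski open set. For example, if $h$ is the hyperplane class of a projective space and $p$ is a linear projection, then $p^*h\leq h$.

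Top intersection numbers of nef classes are monotone for $\leq$ in each argument. Indeed, a product of $\dim T-1$ nef classes is a limit of positive multiples of general complete intersection curves.

Let $N=\dim T$, and let $\alpha,\beta,\gamma$ be nef. The Khovanskii-Teissier inequalities give
\begin{equation}\label{kt}
\alpha^j\beta^{N-j}\leq(\alpha\beta^{N-1})^j\qquad\text{if }\beta^N=1 .
\end{equation}
We also use the reverse Khovanskii-Teissier inequality (\cite{LX,JL}): for $0\leq q\leq N$,
\begin{equation}\label{rkt}
(\beta^q\alpha^{N-q})(\alpha^q\gamma^{N-q})\geq\frac{q!\,(N-q)!}{N!}\,(\alpha^N)(\beta^q\gamma^{N-q}).
\end{equation}

\subsection{Linear systems}
Put $W=H^0(Y,L)$, $D=\dim|dL|$ and $r=\dim G$. For large $d$ the map ${\rm Sym}^dW\to H^0(Y,dL)$ is onto. A smooth $X\in|dL|$ is connected, $K_X$ is very ample, and $H^0(X,L)=W$. The stabilizer of $X$ in $G$ embeds in ${\rm Aut}(X)$, so it is finite. Hence
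\[
N_d=D-r=\frac{L^{n+1}}{(n+1)!}\,d^{n+1}+O(d^n).
\]
For the purpose of taking volumes, $\cM_d(Y)$ may be replaced by the geometric quotient of a dense invariant open subset of $|dL|$.

The rational map $|dL|\dashrightarrow\overline{\mathfrak M}$ defines a nef class over $|dL|$, still denoted by $\lambda$. Put
\[
a_j=\lambda^jh^{D-j}.
\]

\begin{prop}\label{vol}
We have $\Vol(\cM_d(Y))=a_{N_d}/(\delta\,N_d!)$ with $1\leq\delta\leq d^C$. Moreover $a_j\leq a_1^j$, and $a_1=(n+2)!\,N_d\,(1+O(1/d))$. Consequently
\[
\limsup_{d\to\infty}\Vol(\cM_d(Y))^{1/N_d}\leq e\,(n+2)! .
\]
\end{prop}
\pf Let $S\subset|dL|$ be a general linear subspace of codimension $r$, and let $\delta$ be the number of points in which it meets a general orbit. These points come from isolated solutions of $r$ equations of degree $d$ on $G$. So $\delta\leq d^C$ by B\'ezout's theorem. Applying (S3) to a cover of $S$ gives the formula for the volume.

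The bound $a_j\leq a_1^j$ is \eqref{kt}. A general pencil in $|dL|$ is a Lefschetz pencil, so it is a stable family. Adjunction on $Y\times\PP^1$ gives
\[
a_1=(K_Y+dL)^{n+1}+(n+1)(K_Y+dL)^n\cdot dL=(n+2)L^{n+1}d^{n+1}+O(d^n).
\]
The last assertion follows from $N!\geq(N/e)^N$. \eop

\section{The height estimate}
The goal of this section is the following inequality. It is the only place where \eqref{prop} is used.

\begin{prop}\label{ratio}
We have $a_{j+1}\geq d^{-C}a_j$ for $0\leq j<N_d$.
\end{prop}

Let $B$ be a smooth projective curve. A point of a projective space over a finite extension $\CC(B')$ of $\CC(B)$ is a map from $B'$ to that space. Its {\bf height} $\hgt$ is the degree of the pullback of $\cO(1)$, divided by $\deg(B'/B)$. The height of a linear subspace is that of its Pl\"ucker point.

We write $\mu_{\max}$ and $\mu_{\min}$ for the extreme Harder-Narasimhan slopes of a vector bundle on $B$. They are additive under tensor products, and they are multiplied by the degree under finite pullback. A bundle is nef if and only if $\mu_{\min}\geq0$, and ample if and only if $\mu_{\min}>0$.

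By Campana and Flenner (\cite{CF}), an ample bundle becomes a quotient of a direct sum of ample line bundles on some finite cover. An ample line bundle acquires a nonzero section on a further cover, by extracting a root of a section of one of its powers. Therefore:
\begin{equation}\label{cf}
\begin{array}{c}
\text{an ample bundle on $B$ is generically generated}\\
\text{by global sections after a finite base change.}
\end{array}
\end{equation}

For a subvariety $Z$ of the projective space containing $Y$, let $I(Z)\subset{\rm Sym}^dW$ be the space of forms of degree $d$ that vanish on $Z$.

\begin{lm}\label{small}
Let $X$ be a smooth member of $|dL|$ over $\CC(B)$ with a stable model $\cX\to B$. Suppose $\cX$ is smooth over the complement of a nonempty finite set $\Sigma\subset B$. Then there is a projective transform $X'$ of $X$, defined over a finite extension of $\CC(B)$, with
\[
\hgt I(X')\leq d^C(\kappa(X)+|\Sigma|).
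\]
\end{lm}
\pf Take a log resolution $\tilde\cX$ of $\cX$ and of its fibres over $\Sigma$, which is an isomorphism over $B\setminus\Sigma$. Let $\pi:\tilde\cX\to B$ be the projection, $K=K_{\tilde\cX/B}$, and $P$ the pullback of $K_{\cX/B}$. Fix $b\in\Sigma$ and let $F=\pi^*b$. With $\kappa=\kappa(X)$,
\[
K\cdot P^n=P^{n+1}=\kappa,\qquad F\cdot P^n=K_X^n\geq1 .
\]

Let $\mathcal L$ be a divisor on $\tilde\cX$ that extends $L|_X$. Since $K_X\sim_\QQ(d+c)L|_X$, there is a $\QQ$-divisor $\Lambda$, differing from $\mathcal L$ by a divisor supported over $\Sigma$, such that
\[
(d+c)\Lambda\sim_\QQ P+\pi^*\mathfrak b
\]
for a $\QQ$-divisor $\mathfrak b$ of degree one on $B$. The divisor $K_{\cX/B}$ is nef and relatively ample, so the right side is the pullback of an ample divisor on $\cX$. Thus $\Lambda$ is semiample. Put $M=K+\lceil\Lambda\rceil$ and
\[
E_0=\pi_*\cO(K),\qquad E_1=\pi_*\cO(M),\qquad E_2=\pi_*\cO(K+M).
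\]

The bundle $E_0$ is nef by Fujita's theorem (\cite{Fj}). So is $E_1$. Indeed, $\lceil\Lambda\rceil$ is $\QQ$-linearly equivalent to a simple normal crossing divisor with coefficients in $[0,1)$. Hence $\cO(M)$ is a direct summand of the direct image of the relative canonical sheaf of a resolved cyclic cover (\cite[\S3]{EV}), and Fujita's theorem applies to that cover.

Next we bound slopes from above. Let $\Gamma$ be a divisor with $\pi_*\cO(\Gamma)\neq0$, and let $t<\mu_{\max}(\pi_*\cO(\Gamma))$ be an integer. By \eqref{cf}, $\Gamma-tF$ becomes effective after a base change. So $(\Gamma-tF)\cdot P^n\geq0$, and
\[
\mu_{\max}(\pi_*\cO(\Gamma))\leq1+\frac{\Gamma\cdot P^n}{F\cdot P^n}.
\]
We have $0\leq\lceil\Lambda\rceil-\Lambda\leq\pi^*\Sigma$ and $d+c\geq1$. With $\mu=3\kappa+|\Sigma|+2$, it follows that
\begin{equation}\label{slopes}
\mu_{\max}(E_i)\leq\mu\quad(i=0,1,2),\qquad\mu_{\max}(\pi_*\cO(dM))\leq d\mu .
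\end{equation}

Let $\mathcal W$ be the kernel of
\[
\mathcal Hom(E_0,E_1)\longrightarrow\mathcal Hom(\textstyle\bigwedge^2E_0,E_2),\qquad
\varphi\longmapsto\bigl(s\wedge s'\mapsto\varphi(s)s'-\varphi(s')s\bigr).
\]
For $\varphi$ in the generic fibre of $\mathcal W$, the quotient $\varphi(s)/s$ is a rational section of $L|_X$ that does not depend on $s$. It is regular because $|K_X|$ has no base points. So the generic fibre of $\mathcal W$ is $H^0(X,L)=W\otimes\CC(B)$.

Let $\rho\leq d^C$ be the rank of $\mathcal Hom(E_0,E_1)$. All slopes of this bundle lie in $[-\mu,\mu]$, and all slopes of the target are at most $\mu$. Hence $\deg\mathcal W\geq-2\rho\mu$. Every subsheaf of $\mathcal W$ has degree at most $\rho\mu$, so $\mu_{\min}(\mathcal W)\geq-3\rho\mu$.

Put $t=\lfloor3\rho\mu\rfloor+1$. Then $\mathcal W(tb)$ and $E_0(b)$ are ample. By \eqref{cf}, on some finite cover of $B$ there are sections $\varphi_i$ of $\mathcal W(tb)$ that form a basis at the generic point, and a nonzero section $s$ of $E_0(b)$. Let $X'$ be the image of $X$ under the basis $(\varphi_i)$.

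The monomials of degree $d$ in the sections $\varphi_i(s)$ define a map from the trivial bundle with fibre ${\rm Sym}^dW$ to the pullback of $\pi_*\cO(dM)(d(t+1)b)$. Its generic kernel is $I(X')$. So $\hgt I(X')$ is the degree of its image divided by the degree of the cover. By \eqref{slopes} this is at most $\dim{\rm Sym}^dW\cdot(d\mu+d(t+1))\leq d^C\mu$. \eop

We also need a standard form of B\'ezout's theorem.

\begin{lm}\label{bez}
Consider forms of degree $k$ on $\PP^R$ whose coefficients are $\CC$-linear combinations of the coordinates of a point of height $\eta$. Every isolated common zero $z$ satisfies $\hgt z\leq Rk^{R-1}\eta$.
\end{lm}
\pf After a base change everything is defined over $\CC(B)$. The point $z$ is still an isolated zero of $R$ general $\CC$-linear combinations of the forms. These define divisors on $B\times\PP^R$ in the nef class $kH+\eta F$, where $H$ is the hyperplane class and $F$ is a fibre. Intersect them one at a time, keeping at each step a component that contains the graph of $z$. Discarding components can only lower degrees against nef classes. Hence $\hgt z\leq(kH+\eta F)^R\cdot H=Rk^{R-1}\eta$. \eop

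\noindent{\bf Proof of proposition \ref{ratio}:} Let $S\subset|dL|$ be a general linear subspace of codimension $r$. It suffices to prove that $h\leq d^C\lambda$ over $S$. Let $S^\circ\subset S$ be the nonempty open set of smooth hypersurfaces at which $S$ is transverse to the $G$-orbit. Let $f:B\to S$ be a curve that meets $S^\circ$, and let $X$ be the hypersurface over its generic point. We must show that
\begin{equation}\label{goal}
\hgt f\leq d^C\kappa(X).
\end{equation}
We may assume that $X$ has a stable model over $B$. Take $X'$ from lemma \ref{small}, and write $X=\gamma_0X'$ with $\gamma_0\in PGL(W)$.

For $Z\in S$, the span of $I(Y)$ and an equation of $Z$ has Pl\"ucker coordinates that are linear in that equation. This identifies $S$ with a linear subspace of the Pl\"ucker space. The condition $\gamma I(X')\in S$ is thus given by forms of degree at most $d^C$ in the entries of $\gamma$. Their coefficients are linear in the Pl\"ucker coordinates of $I(X')$.

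We claim that $\gamma_0$ is an isolated solution. If $\gamma$ is an invertible solution, then $\tau=\gamma\gamma_0^{-1}$ maps $X$ into $Y$. The variety $Y$ is cut out by forms of a fixed degree less than $d$, and a form of that degree which vanishes on $X$ vanishes on $Y$. Hence $\tau\in G$ and $\tau X\in S$. The claim now follows from transversality and the finiteness of the stabilizer.

The number of entries of $\gamma$ does not depend on $d$. So lemma \ref{bez} gives $\hgt\gamma_0\leq d^C\hgt I(X')$, and then
\[
\hgt f=\hgt(\gamma_0I(X'))\leq d^C\hgt\gamma_0+\hgt I(X')\leq d^C(\kappa(X)+|\Sigma|).
\]
Apply this after a base change of degree $k$ that is totally ramified over $\Sigma$. Both $\hgt f$ and $\kappa(X)$ are multiplied by $k$, while $|\Sigma|$ is unchanged. Letting $k\to\infty$ gives \eqref{goal}. \eop

\section{Degeneration to toric pieces}
\subsection{Construction of the degeneration}
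Choose general $H_1,\dots,H_n\in|L|$ and a point $p$ on the smooth curve $\Gamma=\bigcap H_i$. Let $x_1,\dots,x_n$ be local equations of the $H_i$, and complete them by $x_{n+1}$ to a regular system of parameters at $p$. Trivialize $L$ near $p$.

Let $A_d\subset\ZZ^{n+1}_{\geq0}$ be the set of exponents of the lexicographically lowest monomials of the nonzero sections of $dL$. There is a basis $(s_\alpha)_{\alpha\in A_d}$ of $H^0(Y,dL)$ in which $s_\alpha$ has lowest term $x^\alpha$. In particular $|A_d|=D+1$. The following description is as in \cite{AKL}.

\begin{lm}\label{simplex}
There is a constant $d_1$ such that $A_d$ contains every lattice point of the simplex
\[
\Delta_d=\Bigl\{\alpha\in\mathbb R^{n+1}_{\geq0}:\ \alpha_1+\dots+\alpha_n+\frac{\alpha_{n+1}}{L^{n+1}}\leq d-d_1\Bigr\}.
\]
The volume of $\Delta_d$ is $D+O(d^n)$.
\end{lm}
\pf Choose $d_1\geq2g(\Gamma)$ so that $H^0(Y,d'L)\to H^0(\Gamma,d'L)$ is onto for $d'\geq d_1$. Given a lattice point $\alpha\in\Delta_d$, put $d'=d-\alpha_1-\dots-\alpha_n$. Then $d'\geq d_1$ and $\alpha_{n+1}\leq\deg(d'L|_\Gamma)-2g(\Gamma)$. By Riemann-Roch, some section of $d'L|_\Gamma$ vanishes to order exactly $\alpha_{n+1}$ at $p$. Extend it to $Y$ and multiply by the equation of $\sum_{i\leq n}\alpha_iH_i$. The result has lowest monomial $x^\alpha$. The volume of $\Delta_d$ is $L^{n+1}(d-d_1)^{n+1}/(n+1)!$. \eop

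A {\bf cell} is a lattice polytope $\sigma\subset\Delta_d$ that is lattice equivalent to the polytope of $(Y_\sigma,m_\sigma L_\sigma)$. Here $(Y_\sigma,L_\sigma)$ belongs to a fixed finite list of toric pairs satisfying \eqref{prop}, and $m_\sigma$ is large. A finite family of cells with disjoint interiors is {\bf regular} if there are a function $\nu:A_d\to\ZZ$ and integral affine functions $l_\sigma$ such that
\[
\nu\geq l_\sigma\ \text{ on }A_d,\qquad\text{with equality exactly on }\sigma\cap\ZZ^{n+1}.
\]

Let $\PP^D$ have homogeneous coordinates $(z_\alpha)_{\alpha\in A_d}$. Keeping only the coordinates indexed by $\sigma$ defines a linear projection $p_\sigma:\PP^D\dashrightarrow|m_\sigma L_\sigma|$. It sends $z$ to the hypersurface $Z_\sigma(z)\subset Y_\sigma$ with equation $\sum_{\alpha\in\sigma}z_\alpha y^\alpha=0$. Put $\lambda_\sigma=p_\sigma^*\lambda$ and $h_\sigma=p_\sigma^*h$.

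\begin{prop}\label{deg}
For a regular family of cells and $0\leq j\leq D$,
\[
a_j\geq\Bigl(\sum_\sigma\lambda_\sigma\Bigr)^jh^{D-j}.
\]
\end{prop}
\pf Choose positive integers $w_1\gg\dots\gg w_{n+1}$ so that $x^\alpha$ is the unique monomial of lowest $w$-weight in $s_\alpha$, for every $\alpha\in A_d$. For a large integer $k$, let $X_{z,t}\in|dL|$ be defined by
\[
f_{z,t}=\sum_{\alpha\in A_d}z_\alpha\,t^{\,\nu(\alpha)-k\,w\cdot\alpha}\,s_\alpha .
\]
Resolve the resulting rational map $\PP^D\times\PP^1\dashrightarrow\overline{\mathfrak M}$, and pull back $\lambda$ and the hyperplane class of $\PP^D$. For $t\neq0,\infty$, the map $z\mapsto f_{z,t}$ is a linear isomorphism. So $\lambda^jh^{D-j}$ has degree $a_j$ on a general fibre over $\PP^1$. The fibre over $0$ contains the strict transform of $\PP^D\times\{0\}$. Let $\lambda_0$ be the restriction of $\lambda$ to it. Since both classes are nef,
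\[
a_j\geq\lambda_0^jh^{D-j}.
\]
It remains to prove that $\lambda_0\geq\sum_\sigma\lambda_\sigma$.

For $z$ in a nonempty Zariski open set, the following hold: $X_{z,t}$ is smooth for general $t$, all $Z_\sigma(z)$ are smooth, and the rational map is defined at $(z,0)$. Its value there is the stable limit of $X_{z,t}$ as $t\to0$. We allow $z$ to have coordinates in any algebraically closed extension of $\CC$.

Write $l_\sigma(\alpha)=u_\sigma\cdot\alpha+l_\sigma(0)$, and consider the birational chart of $Y\times\mathbb A^1$ near $(p,0)$ given by
\begin{equation}\label{chart}
x_i=t^{\,kw_i-u_{\sigma,i}}\,y_i,\qquad i=1,\dots,n+1 .
\end{equation}
For large $k$ the exponents are positive. The chart is smooth over $\mathbb A^1$, and its central fibre is the affine space with coordinates $y$. A monomial $x^\beta$ of $s_\alpha$ enters $f_{z,t}$ with the power of $t$ equal to
\[
\nu(\alpha)+k\,w\cdot(\beta-\alpha)-u_\sigma\cdot\beta .
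\]
For $\beta\neq\alpha$ this exceeds $l_\sigma(0)$ once $k$ is large, uniformly in $\beta$. For $\beta=\alpha$ it is at least $l_\sigma(0)$, with equality exactly when $\alpha\in\sigma$. Therefore
\[
t^{-l_\sigma(0)}f_{z,t}\big|_{t=0}=\sum_{\alpha\in\sigma}z_\alpha y^\alpha .
\]

In this chart the total space of the family $X_{z,t}$ is thus smooth over the $t$-line along a dense open subset of $Z_\sigma(z)$. After any base change in $t$, it still contains that subset as a divisor. This divisor is of general type, so by lemma \ref{surv} it is birational to a component of the stable limit. Different cells have different slopes $u_\sigma$. By \eqref{chart} they give different valuations, and hence different components.

Now take for $z$ the geometric generic point of a curve that meets the open set above. Lemma \ref{comp} shows that $\lambda_0-\sum_\sigma\lambda_\sigma$ has nonnegative degree on the curve. \eop

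\subsection{The product inequality}
Neighbouring cells share coefficients, so the $Z_\sigma(z)$ do not vary independently. We deal with this by freezing the coefficients on the boundaries of the cells.

For a cell $\sigma$, write $\cM_\sigma=\cM_{m_\sigma}(Y_\sigma)$. Let $N_\sigma$ be its dimension, $r_\sigma$ the dimension of the corresponding group, and $q_\sigma+1$ the number of lattice points on $\partial\sigma$. Put $j_\sigma=N_\sigma-q_\sigma$. Then $\sigma$ has $j_\sigma+r_\sigma$ interior lattice points, and
\begin{equation}\label{counts}
q_\sigma\leq Cm_\sigma^n,\qquad j_\sigma={\rm vol}(\sigma)+O(m_\sigma^n).
\end{equation}

\begin{prop}\label{product}
Consider a nonempty regular family of cells, and put $j=\sum_\sigma j_\sigma$. Then
\[
\Vol(\cM_d(Y))\geq d^{-C(D-j)}\prod_\sigma m_\sigma^{-Cm_\sigma^n}\Vol(\cM_\sigma).
\]
\end{prop}
\pf First consider a single system $|m_\sigma L_\sigma|$. Let $g_\sigma$ be the pullback of the hyperplane class under the projection to the coefficients on $\partial\sigma$, and put
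\[
\beta_\sigma=\lambda^{j_\sigma}h^{r_\sigma}g_\sigma^{q_\sigma}.
\]
Apply \eqref{rkt} to $(\lambda,g_\sigma,h)$, with $q=q_\sigma$, on a general linear subspace of codimension $r_\sigma$. There $g_\sigma^{q_\sigma}h^{j_\sigma}=1$. By proposition \ref{vol}, on this subspace $\lambda^{q_\sigma}h^{j_\sigma}\leq m_\sigma^{Cq_\sigma}$ and $\lambda^{N_\sigma}\geq N_\sigma!\Vol(\cM_\sigma)$. Hence
\begin{equation}\label{beta}
\frac{\beta_\sigma}{j_\sigma!}\geq m_\sigma^{-Cq_\sigma}\Vol(\cM_\sigma).
\end{equation}

Now let $Q+1$ be the number of points of $A_d$ that are interior to no cell, so that $D=Q+\sum_\sigma(j_\sigma+r_\sigma)$. Let $g$ be the pullback of the hyperplane class under the projection of $\PP^D$ to these $Q+1$ coordinates. Since $g\leq h$ and $h_\sigma\leq h$, proposition \ref{deg} gives
\[
a_j\geq\Bigl(\sum_\sigma\lambda_\sigma\Bigr)^j\cdot g^Q\cdot\prod_\sigma h_\sigma^{r_\sigma}.
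\]
The class $g^Q$ is that of a general fibre of the projection. This fibre is birational to $\prod_\sigma\mathbb A^{j_\sigma+r_\sigma}$, and on it $\lambda_\sigma$ and $h_\sigma$ are pulled back from the factor indexed by $\sigma$. That factor is a general fibre of the projection defining $g_\sigma$. Expanding the power, we obtain
\begin{equation}\label{aj}
\frac{a_j}{j!}\geq\prod_\sigma\frac{\beta_\sigma}{j_\sigma!}.
\end{equation}

As the $m_\sigma$ are large, $D-j\geq Q>r$, so $j<N_d$. Propositions \ref{vol} and \ref{ratio} give
\[
\Vol(\cM_d(Y))\geq d^{-C}\frac{a_{N_d}}{N_d!}\geq d^{-C(D-j)}\frac{a_j}{j!}.
\]
Combine this with \eqref{counts}, \eqref{beta} and \eqref{aj}. \eop

\noindent{\bf Example:} The hyperplanes $\alpha_i\in m\ZZ$ and $\alpha_i-\alpha_{i'}\in m\ZZ$ cut $\mathbb R^{n+1}$ into simplices, each lattice equivalent to the polytope of $(\PP^{n+1},\cO(m))$. We call them {\bf $m$-alcoves}. Let $\theta$ be the convex function on $\mathbb R$ with $\theta(0)=0$ and slope $k$ on $[km,(k+1)m]$ for every $k\in\ZZ$. The $m$-alcoves are the domains of linearity of the convex function
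\[
\nu_m(\alpha)=\sum_i\theta(\alpha_i)+\sum_{i<i'}\theta(\alpha_i-\alpha_{i'}).
\]
So, for large $m$, the $m$-alcoves contained in $\Delta_d$ form a regular family of cells. They cover $\Delta_d$ up to a set of volume at most $Cmd^n$.

\section{Growth of the volume}
Put
\[
\phi_Y(d)=\frac{(n+1)!}{L^{n+1}d^{n+1}}\log\Vol(\cM_d(Y)),
\]
and write $\phi$ when $(Y,L)=(\PP^{n+1},\cO(1))$. These numbers are finite by proposition \ref{ratio}, and bounded above by proposition \ref{vol}.

\begin{prop}\label{rec}
For $m$ large and $d\geq m^2$,
\[
\phi_Y(d)\geq\phi(m)-C\,\frac{\log d}{m}.
\]
\end{prop}
\pf Apply proposition \ref{product} to the $m$-alcoves in $\Delta_d$. Their number is $\vartheta\,L^{n+1}(d/m)^{n+1}$, where $1-Cm/d\leq\vartheta\leq1$. By \eqref{counts} and lemma \ref{simplex},
\[
D-j\leq Cd^{n+1}\Bigl(\frac1m+\frac md\Bigr)\leq\frac{Cd^{n+1}}m .
\]
Taking logarithms gives $\phi_Y(d)\geq\vartheta\,\phi(m)-C(\log d)/m$. If $\phi(m)\leq0$, then $\vartheta\phi(m)\geq\phi(m)$. Otherwise $\vartheta\phi(m)\geq\phi(m)-C/m$, because $\phi$ is bounded above. \eop

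\subsection{The case of projective space}
\noindent{\bf Proof of theorem \ref{main}:} By proposition \ref{rec},
\[
\phi(d)\geq\phi(m)-C\,\frac{\log m}{m}\qquad\text{for }m^2\leq d\leq m^4 .
\]
Fix a large $m$ and put $m_i=m^{2^i}$. Every $d\geq m^2$ lies in an interval $[m_i^2,m_i^4]$. Apply the inequality along the chain $m_0,m_1,\dots,m_i,d$. Since $\sum_i(\log m_i)/m_i\leq C(\log m)/m$, we obtain
\begin{equation}\label{mono}
\phi(d)\geq\phi(m)-C\,\frac{\log m}{m}\qquad\text{for all }d\geq m^2 .
\end{equation}
A single value of $m$ shows that $\liminf\phi>-\infty$. Letting $m\to\infty$ shows that $\liminf\phi\geq\limsup\phi$. Thus $\phi$ has a finite limit, which we call $\log v_n$.

Since $N_d=d^{n+1}/(n+1)!+O(d^n)$, it follows that $\Vol(\cM_d)^{1/N_d}\to v_n$. Proposition \ref{vol} gives $v_n\leq e\,(n+2)!$. Finally, letting $d\to\infty$ in \eqref{mono} gives $\phi(m)\leq\log v_n+C(\log m)/m$, which is the last assertion of the theorem. \eop

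\subsection{Other ambient manifolds}
\noindent{\bf Proof of theorem \ref{gen}:} The upper bound is in proposition \ref{vol}. The lower bound follows from proposition \ref{rec} with $m=\lfloor\sqrt d\rfloor$ and from theorem \ref{main}.

Suppose now that $Y$ is toric. We must show that $\limsup\phi_Y\leq\log v_n$. For this we use $Y$ as one piece of a degeneration of projective space.

Let $k$ be large, and let $\Pi$ be the polytope of $(Y,kL)$. Take $d=C_0k$, where $C_0$ is a fixed integer so large that a lattice translate of $\Pi$, again called $\Pi$, lies in the simplex $\Delta_d$ of $\PP^{n+1}$. Write $\Pi=\bigcap_i\{\ell_i\leq0\}$ with one integral affine function $\ell_i$ for each facet, and put $\psi=\max(0,\max_i\ell_i)$. Let $m=\lfloor\sqrt d\rfloor$.

As cells we take $\Pi$ and all $m$-alcoves in $\Delta_d$ that lie in the interior of a domain of linearity of $\psi$ other than $\Pi$. The number of these domains is bounded, so the cells cover $\Delta_d$ up to volume $Cmd^n$.

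This family is regular. To see it, let $b\geq\max_{A_d}\nu_m$ be an integer. For a large integer $R$, put $\nu=0$ on $A_d\cap\Pi$ and $\nu=R\psi+\nu_m-b$ on the rest of $A_d$. Then $\nu>0$ outside $\Pi$, which is the required condition for $\Pi$. Also $\nu$ is everywhere at least the convex function $R\psi+\nu_m-b$, and it equals that function outside $\Pi$. This gives the condition for each chosen alcove.

Here $D-j\leq Cd^{n+1/2}$, so proposition \ref{product} and theorem \ref{main} give
\[
{\rm vol}(\Delta_d)\log v_n\geq{\rm vol}(\Pi)\,\phi_Y(k)+\bigl({\rm vol}(\Delta_d)-{\rm vol}(\Pi)\bigr)\log v_n-o(d^{n+1}).
\]
The volume of $\Pi$ is a fixed positive multiple of $d^{n+1}$. Hence $\phi_Y(k)\leq\log v_n+o(1)$. \eop

\begin{thebibliography}{99}
\bibitem{Al} V. Alexeev, {\em Kappa classes on KSBA spaces}, preprint, 2023.

\bibitem{An} D. Anderson, {\em Okounkov bodies and toric degenerations}, Math. Ann. {\bf 356} (2013).

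\bibitem{AKL} D. Anderson, A. K\"uronya and V. Lozovanu, {\em Okounkov bodies of finitely generated divisors}, Int. Math. Res. Not. (2014).

\bibitem{A} T. Aubin, {\em \'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. {\bf 102} (1978).

\bibitem{Bi} F. Bihan, {\em Asymptotic behaviour of Betti numbers of real algebraic surfaces}, Comment. Math. Helv. {\bf 78} (2003).

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, {\em Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem{CF} F. Campana and H. Flenner, {\em A characterization of ample vector bundles on a curve}, Math. Ann. {\bf 287} (1990).

\bibitem{CPT} G. Codogni, Zs. Patakfalvi and L. Tasin, {\em Effective positivity of Hodge bundles and applications}, preprint.

\bibitem{EV} H. Esnault and E. Viehweg, {\em Lectures on Vanishing Theorems}, Birkh\"auser, 1992.

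\bibitem{FS} A. Fujiki and G. Schumacher, {\em The moduli space of extremal compact K\"ahler manifolds and generalized Weil-Petersson metrics}, Publ. RIMS {\bf 26} (1990).

\bibitem{Fn} O. Fujino, {\em Semipositivity theorems for moduli problems}, Ann. of Math. {\bf 187} (2018).

\bibitem{Fj} T. Fujita, {\em On K\"ahler fiber spaces over curves}, J. Math. Soc. Japan {\bf 30} (1978).

\bibitem{Gr} S. Grushevsky, {\em Explicit upper bound for the Weil-Petersson volumes}, arXiv:math/0003217.

\bibitem{JL} C. Jiang and Z. Li, {\em Algebraic reverse Khovanskii-Teissier inequality via Okounkov bodies}, Math. Z. {\bf 305} (2023).

\bibitem{Ka} Y. Kawamata, {\em On the length of an extremal rational curve}, Invent. Math. {\bf 105} (1991).

\bibitem{K90} J. Koll\'ar, {\em Projectivity of complete moduli}, J. Differential Geom. {\bf 32} (1990).

\bibitem{K23} J. Koll\'ar, {\em Families of Varieties of General Type}, Cambridge University Press, 2023.

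\bibitem{LX} B. Lehmann and J. Xiao, {\em Correspondences between convex geometry and complex geometry}, \'Epijournal G\'eom. Alg\'ebrique {\bf 1} (2017).

\bibitem{MZ} Yu. Manin and P. Zograf, {\em Invertible cohomological field theories and Weil-Petersson volumes}, Ann. Inst. Fourier {\bf 50} (2000).

\bibitem{Mi} M. Mirzakhani, {\em Growth of Weil-Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. {\bf 94} (2013).

\bibitem{MiZ} M. Mirzakhani and P. Zograf, {\em Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. {\bf 25} (2015).

\bibitem{PX} Zs. Patakfalvi and C. Xu, {\em Ampleness of the CM line bundle on the moduli space of canonically polarized varieties}, Algebr. Geom. {\bf 4} (2017).

\bibitem{Pe} R. Penner, {\em Weil-Petersson volumes}, J. Differential Geom. {\bf 35} (1992).

\bibitem{Sc} G. Schumacher, {\em Positivity of relative canonical bundles and applications}, Invent. Math. {\bf 190} (2012).

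\bibitem{ST} G. Schumacher and S. Trapani, {\em Estimates of Weil-Petersson volumes via effective divisors}, Comm. Math. Phys. {\bf 222} (2001).

\bibitem{SSW} J. Song, J. Sturm and X. Wang, {\em Riemannian geometry of K\"ahler-Einstein currents III: compactness of K\"ahler-Einstein manifolds of negative scalar curvature}, arXiv:2003.04709.

\bibitem{V} O. Viro, {\em Patchworking real algebraic varieties}, arXiv:math/0611382.

\bibitem{Y} S.-T. Yau, {\em On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. {\bf 31} (1978).
\end{thebibliography}
\end{document}
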